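# On K-stability of complete intersections of large index

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth complete intersection of dimension $n$ and multidegree $(d_1,\dots,d_c)$ is K-stable if
$$C\,c\log^2(n/c)\le d_1+\dots+d_c\le(\tfrac12-\varepsilon)n,$$
where $C$ depends only on $\varepsilon$. In this range the index exceeds half the dimension, and the codimension may be proportional to the dimension. The proof combines the properness of K-moduli with a new upper bound for the expected order of vanishing of a valuation, in terms of the lines of high contact at the generic point.

## 1. Introduction

K-polystable Fano varieties of fixed dimension and volume have a projective moduli space. Its properness was the last step in the construction. Blum, Halpern-Leistner, Liu and Xu [BHLX21] reduced it to the existence of optimal destabilizations, which was then proved in [LXZ22]. The general theory does not say which varieties the moduli space contains, and this is unknown for the most classical examples.

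**Conjecture 1.1** (see [CDG26], [XZ26]). A smooth Fano complete intersection in projective space is K-stable, unless it is a linear space or a quadric.

The conjecture holds for a general complete intersection of each multidegree [CDG26]. For *every* smooth hypersurface it was proved in index one by Fujita [Fuj19], and in index $\iota=2$ or $n\ge\iota^3$ by Abban and Zhuang [AZ22, AZ23]. Kefeng Liu and Hao Xu [LX26] treat quartics and the range $n\le 2d$, and we refer to their paper for the recent work on cubics. In higher codimension, known cases include intersections of two quadrics [AGP06], index one with $n\ge10c$ [Zhu20], and multidegree $(2,n)$ [Hu26].

This paper concerns large index and arbitrary codimension. Given a smooth complete intersection $X$, we write it as a limit of K-stable ones. Properness supplies a second limit $Z$, which is K-polystable. If the two families differ, then $Z$ defines a valuation that destabilizes $X$. We show that no such valuation exists, without classifying the possible $Z$.

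### 1.1. Main results

**Theorem 1.2.** *For each $\varepsilon\in(0,\frac12)$ there is a constant $C$ with the following property. Let $X\subset\mathbb P^{n+c}_{\mathbb C}$ be a smooth complete intersection of hypersurfaces of degrees $d_1,\dots,d_c\ge2$. If*
$$C\,c\,\log^2(n/c)\ \le\ d_1+\dots+d_c\ \le\ \Big(\frac12-\varepsilon\Big)n,\tag{1.1}$$
*then $X$ is K-stable. In particular, $X$ admits a Kähler–Einstein metric.*

The first inequality involves only the mean of the degrees, and holds whenever that mean is at least $C\log^2n$. The theorem also applies to bounded degrees. For example, if $\delta$ is larger than an absolute constant, it covers all smooth intersections of $c$ hypersurfaces of degree $\delta$ in dimension $3\delta c$, for every $c$.

Theorem 1.2 does not settle Conjecture 1.1. It says nothing about index at most $n/2$, or about mean degree small compared to $\log^2(n/c)$. The constant $C$ is effective, but we have not tried to make it small.

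**Corollary 1.3.** *In the range (1.1), the coarse moduli space of smooth complete intersections is quasi-projective.*

For special multidegrees, quasi-projectivity was proved by Benoist using geometric invariant theory [Ben14].

The main new tool holds for all Fano multidegrees. At a point of $X$, the lines with contact of order greater than $k$ form a subscheme of the projectivized tangent space. Let $E$ be a prime divisor over $X$. We write $\operatorname{ch}_k(E)$ for the normalized order along $E$ of the Chow form of this subscheme, computed in a logarithmic frame (§2.4).

**Theorem 1.4.** *Let $X$ be a smooth Fano complete intersection of dimension $n$ with hyperplane class $H$. For every prime divisor $E$ over $X$,*
$$(n+1)S_H(E)\le A_X(E)+\sum_{k\ge2}\frac{\operatorname{ch}_k(E)}{k(k-1)}.$$

To prove Theorem 1.4, we estimate a generalized Wronskian in a basis built from Pukhlikov's hypertangent divisors [Puk98]. We then use invariant theory to move the Chow forms from the generic point to the base loci of the valuation, where the smoothness of $X$ controls them. For a destabilizing valuation, this forces the successive minima of those base loci to be nearly equal. A Bézout-type inequality and the semistability of $T_Z$ show that they cannot be.

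Comparing $X$ with a K-polystable replacement is the moduli continuity method. We take from [LX26] the idea of applying the semistability of $T_Z$ to jets of the limiting hyperplane system.

Section 2 fixes notation, and §3 proves Theorem 1.4. Successive minima are studied in §4 and used to bound the Chow norms in §5. In §6 we extract two inequalities from the K-polystable replacement. Theorem 1.2 and Corollary 1.3 are proved in §7.

## 2. Preliminaries

### 2.1. Conventions

We work over $\mathbb C$. Throughout, $X=\{f_1=\dots=f_c=0\}\subset\mathbb P^{N-1}$ is a smooth Fano complete intersection with $d_j=\deg f_j\ge2$, and $Y\subset\mathbb A^N$ is its affine cone. We set
$$N=n+c+1,\qquad d=\sum_jd_j,\qquad e=d-c,\qquad \iota=N-d=n+1-e,$$
so that $-K_X=\iota H$. We write $x_+=\max(x,0)$.

### 2.2. K-stability

For a $\mathbb Q$-Fano variety $Z$, let $\delta_m(Z)$ be the infimum of the log canonical thresholds of the divisors $\frac1{mh}\sum_{i=1}^h\{s_i=0\}$, where $s_1,\dots,s_h$ is a basis of $H^0(-mK_Z)$. Then $Z$ is K-semistable if and only if $\lim_m\delta_m(Z)\ge1$ [BJ20]. K-semistability is open in families [BLX22]. We use three further results.

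**Theorem 2.1** ([BHLX21], [LXZ22]; see also [AHH23, Theorem A.8]). *After a finite base change, a family of K-semistable $\mathbb Q$-Fano varieties over a punctured curve extends to a $\mathbb Q$-Gorenstein family of $\mathbb Q$-Fano varieties with K-polystable special fiber.*

**Theorem 2.2** ([DGP24, Theorem A], with the Yau–Tian–Donaldson theorem of [LXZ22]). *If $Z$ is a K-polystable $\mathbb Q$-Fano variety, then $T_Z$ is slope semistable with respect to $-K_Z$.*

**Theorem 2.3** ([CDG26]). *A general Fano complete intersection of any multidegree is K-polystable.*

### 2.3. Chow norms

Let $(K,v)$ be a discretely valued field with valuation ring $\mathcal O_v$ and residue characteristic zero. Let $M$ be a lattice in an $n$-dimensional $K$-vector space $V$. A basis of $M$ determines a valuation on every tensor construction on $V$, namely the minimum of the valuations of the coordinates.

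Let $g_1,\dots,g_r\in\operatorname{Sym}V$ be a regular sequence of forms, and let $\delta$ be the product of their degrees. Its *Chow form* is
$$(\ell_1,\dots,\ell_{n-r})\mapsto\operatorname{Res}(g_1,\dots,g_r,\ell_1,\dots,\ell_{n-r})\in(\det V)^{\otimes\delta},\qquad \ell_i\in V.$$
It is a polynomial of degree $\delta$ in the Plücker coordinates of $\ell_1\wedge\dots\wedge\ell_{n-r}$. The *Chow norm* is
$$\operatorname{ch}(g_1,\dots,g_r)=\frac1\delta\min_{\ell_i\in M}v(\operatorname{Res}(g,\ell)),$$
with the resultant computed in a basis of $M$. The minimum is attained whenever the reductions of the $\ell_i$ are general. We refer to [GKZ94] for resultants.

### 2.4. Valuations on a family

Let $\mathcal O$ be the local ring of a smooth curve at a closed point, with uniformizer $t$ and fraction field $K_0$. Let $\mathcal X\subset\mathbb P^{N-1}_{\mathcal O}$ be a smooth family of complete intersections with special fiber $X$. We denote its equations again by $f_j$, and its homogeneous coordinate ring by $R=\bigoplus R_m$.

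Fix a divisorial valuation $v$ of $K=\mathbb C(\mathcal X)$, with value group $\mathbb Z$, such that $v(t)=1$. We evaluate $v$ on $R_m$ by trivializing $H$ at the center of $v$. Set
$$A=A_{\mathcal X}(v)-1,\qquad w_m=\sup\sum_iv(s_i),\qquad S=\limsup_m\frac{w_m}{m\operatorname{rk}R_m},$$
where the supremum runs over all $\mathcal O$-bases $(s_i)$ of $R_m$.

The space $\operatorname{Der}_{K_0}(K)$ contains two lattices
$$\Lambda=\operatorname{Der}_{\mathcal O}(\mathcal O_v)\ \subset\ \Lambda_0=T_{\mathcal X/\mathcal O}\otimes\mathcal O_v.$$
Write $\Lambda_0/\Lambda\simeq\bigoplus_l\mathcal O_v/t^{a_l}$ with $a_1\ge\dots\ge a_n\ge0$. Since $v(t)=1$, a model extracting $v$ is smooth over $\mathcal O$ at the generic point of that divisor. Comparing relative canonical forms gives
$$a_1+\dots+a_n=A.$$

For $\partial_1,\dots,\partial_q\in\Lambda$, the *Taylor map*
$$\mathcal T\colon K\to K[[\zeta_1,\dots,\zeta_q]],\qquad g\mapsto \exp(\zeta_1\partial_1)\cdots\exp(\zeta_q\partial_q)\,g\tag{2.1}$$
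is a ring homomorphism. Every coefficient of $\mathcal T(g)$ has valuation at least $v(g)$.

Next, write $f_j(x+h)=\sum_lf_{j,l}(x;h)$, with $f_{j,l}$ of degree $l$ in $h$. Homogeneity gives
$$f_{j,l}(x;h+ax)=\sum_{l'\le l}\binom{d_j-l'}{l-l'}a^{l-l'}f_{j,l'}(x;h).\tag{2.2}$$
Let $\mathcal E=\Omega_{\mathcal X/\mathcal O}(1)$. At $[x]\in X$, the fiber of $\mathcal E^*$ is $T_xY/\mathbb Cx$, and similarly on the generic fiber. The *Taylor forms of order at most $k$* are the $f_{j,l}(x;\cdot)$ with $2\le l\le\min(k,d_j)$, restricted to a complement of $x$ in $T_xY$. Set
$$r_k=\sum_j(\min(k,d_j)-1),\qquad \bar r_k=r_k+c,\qquad u_k=\sum_j\sum_{l=2}^{\min(k,d_j)}\frac{d_j-l}l.$$
Thus $r_k$ is the number of these forms.

By (2.2), a change of complement alters the Taylor forms triangularly, so it does not affect their Chow form. If $\delta$ is the product of their degrees, we obtain a section
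$$\mathcal C_k\in H^0\big(\mathcal X,(\operatorname{Sym}^\delta\mathcal E^*)^{\otimes(n-r_k)}\otimes(\det\mathcal E)^{\otimes\delta}\otimes\mathcal O_{\mathcal X}(\delta u_k)\big).\tag{2.3}$$
All $e$ Taylor forms together define the scheme of lines in $X$ through $[x]$. Lines through a general point are free, so at such a point these forms are a regular sequence. The same then holds at the generic point of $\mathcal X$.

We define $\operatorname{ch}_k$ to be the Chow norm, with respect to $\Lambda^*$, of the Taylor forms of order at most $k$ at the generic point. It is constant for $k\ge\max d_j$, and we call this value $\operatorname{ch}_\infty$.

Finally, put $p_k=\frac1{k(k-1)}$ for $k\ge2$. Since $\sum_{k\ge l}p_k=\frac1{l-1}$,
$$\sum_kp_kr_k=\eta,\qquad\sum_kp_ku_k=e-\eta,\qquad\text{where }\ \eta=\sum_j\sum_{l=1}^{d_j-1}\frac1l.\tag{2.4}$$

## 3. The Wronskian inequality

In this section we prove the following version of Theorem 1.4 for families.

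**Theorem 3.1.** *In the setting of §2.4,*
$$(n+1)S\le A+\sum_kp_k\operatorname{ch}_k.$$

To recover Theorem 1.4, take the constant family and let $v$ be the monomial valuation with weights $(1,1)$ along $E$ and $\{t=0\}$. Then $A=A_X(E)$ and $S\ge S_H(E)$. The lattice $\Lambda$ is generated by the vector fields logarithmic along $E$.

### 3.1. Two determinant estimates

Give $P=K[z_1,\dots,z_n]$ the valuation defined by the monomial basis. For a finite linearly independent set $\mathcal S\subset P$, let $v(\mathcal S)$ be the valuation of the wedge product of its elements.

**Lemma 3.2.** *Let $g_1,\dots,g_n\in P$ be a regular sequence of forms of degrees $k_i$, and let $B$ be a homogeneous basis of $P$ over $K[g_1,\dots,g_n]$. Put $\gamma_i=\operatorname{ch}(g_1,\dots,g_i)$ and $\gamma_0=0$. Fix real numbers $0<\rho_1\le\dots\le\rho_n$.*

*For real $m\ge0$, let $\mathcal S_m$ be a set of products $g^\alpha b$ with $b\in B$. Assume there is a constant $C_0$ such that $\mathcal S_m$ contains every product with $\sum\rho_ik_i\alpha_i\le m-C_0$ and none with $\sum\rho_ik_i\alpha_i>m+C_0$. Then*
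$$v(\mathcal S_m)\le\frac{m^{n+1}}{(n+1)!\,\rho_1\cdots\rho_n}\sum_{i=1}^n\frac{\gamma_i-\gamma_{i-1}}{\rho_i}+O(m^n).$$

*Proof.* We use induction on $n$, the case $n=0$ being trivial.

If $\mathcal S\subset\mathcal S'$, then $v(\mathcal S)\le v(\mathcal S')-\sum_{s\in\mathcal S'\setminus\mathcal S}v(s)$. Any family as in the statement is contained in any other after a bounded shift of $m$. The difference consists of $O(m^{n-1})$ elements, each of valuation $O(m)$. It therefore suffices to treat
$$\mathcal S_m=\Big\{g^\alpha b:\ \sum_{i<n}\rho_ik_i\alpha_i+\rho_n(k_n\alpha_n+\deg b)\le m\Big\}.$$

Write $g'=(g_1,\dots,g_{n-1})$ and $\delta'=k_1\cdots k_{n-1}$. After a general change of coordinates over $\mathcal O_v$, the restriction of $g'$ to $z_n=0$ is a regular sequence with the same Chow norms $\gamma_1,\dots,\gamma_{n-1}$. Let $B'$ be a homogeneous basis of $K[z_1,\dots,z_{n-1}]$ over the subring generated by these restrictions. Set
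$$\mathcal S_m'=\Big\{g'^{\alpha}z_n^ab':\ b'\in B',\ \sum_{i<n}\rho_ik_i\alpha_i+\rho_n(a+\deg b')\le m\Big\}.$$
In degree $l$, both $\mathcal S_m$ and $\mathcal S'_m$ are bases of the degree $l$ part of the ideal generated by the $g'^\alpha$ with
$$\sum_{i<n}(\rho_n-\rho_i)k_i\alpha_i\ge\rho_nl-m.$$
Here we use $\rho_n\ge\rho_i$. The change of basis is block triangular with respect to $\alpha$. Its diagonal blocks compare the two bases $\{g_n^ab\}$ and $\{z_n^ab'\}$ in a graded piece $Q_{l'}$ of $Q=P/(g')$.

For large $l'$, the space $Q_{l'}$ has dimension $\delta'$. Replacing $l'$ by $l'+k_n$ multiplies the determinant of the block by the norm of $g_n/z_n^{k_n}\in Q[z_n^{-1}]_0$. By Poisson's formula this norm is $\pm\operatorname{Res}(g)/\operatorname{Res}(g',z_n)^{k_n}$, which has valuation $k_n\delta'(\gamma_n-\gamma_{n-1})$. The determinant of the block thus has valuation $l'\delta'(\gamma_n-\gamma_{n-1})+O(1)$. Hence
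$$v(\mathcal S_m)=v(\mathcal S'_m)+(\gamma_n-\gamma_{n-1})\sum_{\mathcal S'_m}a+O(m^n).\tag{3.1}$$

The number of elements of $\mathcal S'_m$ with exponent $a$ has leading term $(m-\rho_na)^{n-1}/((n-1)!\,\rho_1\cdots\rho_{n-1})$. Therefore
$$\sum_{\mathcal S'_m}a=\frac{m^{n+1}}{(n+1)!\,\rho_1\cdots\rho_n}\cdot\frac1{\rho_n}+O(m^n).$$
Finally, the coefficient matrix of $\mathcal S_m'$ is block triangular with respect to the power of $z_n$. So
$$v(\mathcal S'_m)\le\sum_av\big(\{(g'^\alpha b')|_{z_n=0}:\ g'^\alpha z_n^ab'\in\mathcal S'_m\}\big).$$
Apply the induction hypothesis to each term, with parameter $m-\rho_na$. Summing over $a$ and substituting in (3.1) gives the lemma. ∎

**Lemma 3.3.** *Let $y_0,\dots,y_n\in R\otimes_{\mathcal O}K$ be a homogeneous system of parameters of degrees $m_i$. Let $B$ be a homogeneous basis of $R\otimes K$ over $K[y]$. The determinant of the products $y^\alpha b$ of degree $m$, relative to an $\mathcal O$-basis of $R_m$, has valuation*
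$$\epsilon(m)=\frac{m^{n+1}}{(n+1)!\,m_0\cdots m_n}\,v(\operatorname{Res}(f_1,\dots,f_c,y_0,\dots,y_n))+O(m^n).$$

*Proof.* Lift $y$ and $B$ to the polynomial ring in $N$ variables. Let $\tilde\epsilon(m)$ be the valuation of the determinant of the products $f^\beta y^\alpha b$ of degree $m$, relative to the monomials. Let $T$ be the shift $m\mapsto m-1$.

The Koszul complex of $f$ resolves $R$ over $\mathcal O$, so $\epsilon=\prod_j(1-T^{d_j})\tilde\epsilon$. For large $m$, consider the degree $m$ part of the Koszul complex of $(f,y)$. Its determinant is $\pm1$ in the bases formed from the products $f^\beta y^\alpha b$. By Cayley's theorem [GKZ94, Chapters 3 and 13], it is $\pm\operatorname{Res}(f,y)$ in the monomial bases. Thus
$$\prod_i(1-T^{m_i})\,\epsilon(m)=v(\operatorname{Res}(f,y))$$
for large $m$, which implies the formula. ∎

### 3.2. Proof of Theorem 3.1

Let $x\in\mathcal X(\mathcal O_v)$ be the tautological point. Choose coordinates $X_i$ such that $x=(1,x_1,\dots,x_{N-1})$ with $x_i\in\mathcal O_v$, and put $z_i=X_i-x_iX_0\in R_1\otimes\mathcal O_v$. Then $f_j=\sum_{l\ge1}X_0^{d_j-l}f_{j,l}(z)$. Consider the hypertangent forms
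$$y_{j,l}=\sum_{p=1}^lX_0^{l-p}f_{j,p}(z),\qquad1\le l<d_j.$$
Since $f_j=0$ in $R$, the form $y_{j,l}$ vanishes to order $l+1$ at $x$. Its leading term is the Taylor form $-f_{j,l+1}$.

List the Taylor forms as $g_1,\dots,g_e$ in order of increasing degree. Complete them by general elements $g_{e+1},\dots,g_n\in\Lambda^*$, and lift the latter to $K$-linear forms $\ell_i$ in $z$. Then
$$(R\otimes K)/(X_0,y,\ell)\simeq\operatorname{Sym}(\Lambda^*\otimes K)/(g).$$
Choose a homogeneous basis $B$ of this algebra and lift it to forms in $z$. The products $X_0^qy^\alpha\ell^\beta b$ of degree $m$ form a basis $\mathcal B_m$ of $R_m\otimes K$.

Up to sign, the leading terms at $x$ of the elements of $\mathcal B_m$ form a set $\mathcal S_m$ as in Lemma 3.2. Here $\rho_i=(k-1)/k$ for a Taylor form of degree $k$, and $\rho_i=1$ for $i>e$. We have $\prod\rho_i=1/\deg X$ and $\gamma_i=\operatorname{ch}_\infty$ for $i\ge e$. Put
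$$U_m=\frac{m^{n+1}\deg X}{(n+1)!}\sim\frac{m\operatorname{rk}R_m}{n+1}.$$
Since $\frac k{k-1}=1+\sum_{k'\ge k}p_{k'}$, Lemma 3.2 gives
$$v(\mathcal S_m)\le U_m\Big(\operatorname{ch}_\infty+\sum_kp_k\operatorname{ch}_k\Big)+O(m^n).\tag{3.2}$$

Reducing modulo $X_0$ shows that $\pm\operatorname{Res}(f,X_0,y,\ell)$ is the resultant of all the $f_{j,l}(z)$ and the $\ell_i$. By smoothness, the $f_{j,1}$ are part of an $\mathcal O_v$-basis of the linear forms in $z$. Up to a unit, this resultant is therefore $\operatorname{Res}(g)$ computed in a basis of $\Lambda_0^*$. Its valuation is $(\operatorname{ch}_\infty-A)\prod_j d_j!$. By Lemma 3.3, the determinant of $\mathcal B_m$ has valuation
$$\epsilon(m)=U_m(\operatorname{ch}_\infty-A)+O(m^n).\tag{3.3}$$

Let $\mathcal T$ be the Taylor map of a basis of $\Lambda$, and extend $s\mapsto\mathcal T(s/X_0^m)$ linearly to $R_m\otimes K$. For an $\mathcal O$-basis $(s_i)$ of $R_m$, every maximal minor of the matrix of Taylor coefficients has valuation at least $\sum v(s_i)$. For $\mathcal B_m$, that matrix is block triangular with respect to the order at $x$, so it has a maximal minor of valuation $v(\mathcal S_m)$. Hence
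$$w_m+\epsilon(m)\le v(\mathcal S_m).$$
Together with (3.2) and (3.3), this proves the theorem. ∎

## 4. Successive minima

For $\theta\in\mathbb R$, let $B_\theta\subset X$ be the common zero locus of all $g\in R_m$, $m\ge1$, with $v(g)>m\theta$. These closed sets increase with $\theta$. They are empty for $\theta<0$, and $B_0$ contains the center of $v$. Define
$$\tau_j=\inf\{\theta:\dim B_\theta\ge j\},\qquad0=\tau_0\le\tau_1\le\dots\le\tau_n.$$

The first inequality below is a form of Zhang's inequality [Zha95]. The second is of the same kind as the multiplicity inequalities in [dFEM04] and [AI20].

**Proposition 4.1.** *The following hold.*

1. $\tau_0+\dots+\tau_n\le(n+1)S$.
2. $\tau_{n-q+1}\cdots\tau_n\le(\deg X)\,a_1\cdots a_q$ *for* $0\le q\le n$.

*Proof.* Choose $\theta_j<\tau_j$, so that $\dim B_{\theta_j}<j$. For $m$ sufficiently divisible, we can successively choose $g_n,\dots,g_0\in R_m$ with $v(g_j)\ge m\theta_j$ whose restrictions to $X$ form a regular sequence.

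The ring $R$ is then free over $\mathcal O[g_0,\dots,g_n]$, on a finite homogeneous basis. Estimating $w_l$ from below by the resulting basis of $R_l$ gives $\sum\theta_j\le(n+1)S$. This proves (1).

For (2), we may assume $q\ge1$ and $\theta_j>0$ for $j>n-q$. Put $g=(g_{n-q+1},\dots,g_n)$ and $\theta=(\theta_{n-q+1},\dots,\theta_n)$. Complete $g$ to a system of parameters by general linear forms $y_0,\dots,y_{n-q}$. The ring $\mathcal A=R[y_0^{-1}]_0$ lies in $\mathcal O_v$. It is free of rank $m^q\deg X$ over $\mathcal O[y/y_0,g/y_0^m]$.

Let $T'\subset\operatorname{Der}_{K_0}(K)$ be the $q$-dimensional subspace that kills all the $y_i/y_0$. The module $(\Lambda_0\cap T')/(\Lambda\cap T')$ embeds in $\Lambda_0/\Lambda$, so its elementary divisors satisfy $a'_l\le a_l$. Let $\mathcal T$ be the Taylor map of a basis of $\Lambda\cap T'$ adapted to them. For an integer $\lambda>0$, let
$$\mathcal N\subset(\mathcal O_v/t^\lambda)[[\zeta_1,\dots,\zeta_q]]$$
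be the $\mathcal O_v$-span of $\mathcal T(\mathcal A)$. It is a subalgebra.

The map $\mathcal T$ is linear over $\mathcal O[y/y_0]$ and does not decrease valuations. Therefore
$$\operatorname{length}\mathcal N\le m^q\deg X\sum_{\alpha\in\mathbb N^q}(\lambda-m\,\theta\cdot\alpha)_+.$$
On the other hand, the differentials of elements of $\mathcal A$ generate $(\Lambda_0\cap T')^*$. So $\mathcal N$ contains an element $t^{a'_l}\zeta_l+O(\zeta^2)$ for each $l$. Taking products and filtering by the order in $\zeta$, we get
$$\operatorname{length}\mathcal N\ge\sum_{\alpha\in\mathbb N^q}(\lambda-a'\cdot\alpha)_+.$$
In particular every $a'_l$ is positive. Comparing the coefficients of $\lambda^{q+1}$ as $\lambda\to\infty$ gives $\theta_{n-q+1}\cdots\theta_n\le(\deg X)\prod a'_l$, and (2) follows. ∎

## 5. Bounds for the Chow norms

The goal of this section is the following estimate.

**Proposition 5.1.** *If $k\ge2$, $i\ge1$ and $2\bar r_k+2i\le n$, then*
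$$\operatorname{ch}_k\le r_k\,\frac{a_1+\dots+a_i}i+\Big(u_k+\frac{r_ke}i\Big)\tau_{2\bar r_k+2i}.$$

Fix such $k$ and $i$. Call a point of $X$ *good* if its Taylor forms of order at most $k$ remain a regular sequence on every subspace of codimension $i$ of the tangent space. The remaining points form a closed set $\Sigma\subset X$.

### 5.1. The dimension of $\Sigma$

The next count is in the spirit of the work of Beheshti and Riedl on lines in hypersurfaces [BR21].

**Lemma 5.2.** $\dim\Sigma<2\bar r_k+2i$.

*Proof.* Consider
$$\Gamma=\Big\{(x,h,[\lambda])\in(Y\setminus0)\times\mathbb A^N\times\mathbb P^{\bar r_k-1}:\ \sum_j\sum_{l=1}^{\min(k,d_j)}\lambda_{j,l}\,d_hf_{j,l}(x;h)=0\Big\}.$$
Let $\Gamma^\circ$ be the constructible subset where $\lambda_{j,1}\ne0$ for every $j$ such that $(\lambda_{j,l})_l\neq0$. By (2.2), replacing $h$ by $h-ax$ defines an action of $\mathbb G_a$ on $\Gamma$. It replaces $\lambda_{j,1}$ by $\sum_l\binom{d_j-1}{l-1}a^{l-1}\lambda_{j,l}$. Hence $\Gamma^\circ$ is dense in $\Gamma$.

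Fix $h$ and a point $[\lambda]$ of this kind. The top degree part in $x$ of the defining equation is a nontrivial linear combination of the $df_j(x)$. As $X$ is smooth, it has no zero on $Y\setminus0$. So the equation has only finitely many solutions $x\in Y$. We conclude that
$$\dim\Gamma\le N+\bar r_k-1.\tag{5.1}$$

Now let $[x]\in\Sigma$. There is a subspace $L\subset T_xY$ of codimension $i$, containing $x$, on which the $r_k$ Taylor forms vanish along an irreducible variety $Q\subset\mathbb P(L)$ of dimension at least $n+1-i-r_k$. At each point of $Q$, their differentials are linearly dependent on $L$.

These differentials define a map of bundles
$$\bigoplus_{j}\bigoplus_{l=2}^{\min(k,d_j)}\mathcal O(1-l)\to(T_xY)^*\otimes\mathcal O$$
on $\mathbb P(T_xY)$. Let $\mathcal P$ be the bundle of lines in the source. The line bundle $\mathcal O_{\mathcal P}(1)$ is ample because $l\ge2$.

The points of $\mathcal P$ over $Q$ whose covector vanishes on $L$ form a closed set of dimension at least $\dim Q$. On this set, the covector is given by $i$ sections of $\mathcal O_{\mathcal P}(1)$. It therefore vanishes on a nonempty subset of dimension at least $n+1-2i-r_k$.

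A covector that vanishes on $T_xY$ is a combination of the $df_j(x)$. Allowing $h$ to scale, we find that the fiber of $\Gamma$ over $x$ has dimension at least $n+2-2i-r_k$. With (5.1), this gives
$$(\dim\Sigma+1)+(n+2-2i-r_k)\le n+c+\bar r_k.$$
Hence $\dim\Sigma\le2\bar r_k+2i-3$. ∎

### 5.2. Proof of Proposition 5.1

Let $\theta>\tau_{2\bar r_k+2i}$. By Lemma 5.2, the set $B_\theta$ contains a good point $\bar x$. We will build from $\mathcal C_k$ a section that does not vanish at $\bar x$.

Put $V=\mathcal E_{\bar x}$ and $r=r_k$, and let $\delta$ be as in (2.3). Consider a one-parameter subgroup of $\mathrm{GL}(V)$ with eigenbasis $z_1,\dots,z_n$ and weights $b_1\ge\dots\ge b_n$. For a nonzero tensor, let $\mu$ denote the smallest weight of a nonzero component. It is additive under tensor products.

We first bound $\mu(\mathcal C_k(\bar x))$, as in the Chow weight estimates of [EF02]. Since $\bar x$ is good, $\mathcal C_k(\bar x)$ is nonzero at some $(z_1,\dots,z_i,\ell_{i+1},\dots,\ell_{n-r})$. The Plücker coordinates that are nonzero there have index sets $I\supset\{1,\dots,i\}$. Twisted by $\det V$, such a coordinate has weight $\sum_{l\notin I}b_l\le rb_{i+1}$. Hence
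$$\mu(\mathcal C_k(\bar x))\le\delta r\,b_{i+1}\le\frac{\delta r}i(b_1+\dots+b_i).\tag{5.2}$$

Since $\det\mathcal E\simeq\mathcal O_{\mathcal X}(e-1)$, the bundle
$$(\wedge^i\mathcal E^*)(e)\simeq\Omega^{n-i}_{\mathcal X/\mathcal O}(n-i+1)$$
is globally generated. A finite list of generating sections defines a section $\pi$ of $(\wedge^i\mathcal E^*)(e)\otimes W$, for a fixed vector space $W$. Its components span $\wedge^iV^*$, so $\mu(\pi(\bar x))=-(b_1+\dots+b_i)$. By (5.2), the tensor
$$\Xi=\mathcal C_k^{\otimes i}\otimes\pi^{\otimes\delta r}$$
satisfies $\mu(\Xi(\bar x))\le0$ for every one-parameter subgroup.

By the Hilbert–Mumford criterion, there is a homogeneous $\mathrm{GL}(V)$-invariant polynomial $\Phi$, of degree $p>0$, with $\Phi(\Xi(\bar x))\ne0$. By invariance, $g=\Phi(\Xi)$ is a global section of $\mathcal O_{\mathcal X}(p\delta(iu_k+re))$, and it can be computed in any frame of $\mathcal E\otimes K$.

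In a basis of $\Lambda^*$, the coordinates of $\mathcal C_k$ have valuation at least $\delta\operatorname{ch}_k$. Those of $\pi$ have valuation at least $-(a_1+\dots+a_i)$. Since $g$ does not vanish at $\bar x\in B_\theta$,
$$p\delta\big(i\operatorname{ch}_k-r(a_1+\dots+a_i)\big)\le v(g)\le p\delta(iu_k+re)\,\theta.$$
Dividing by $p\delta i$ and letting $\theta$ decrease to $\tau_{2\bar r_k+2i}$ completes the proof. ∎

## 6. K-polystable replacements

By Theorem 2.3 and openness, we can choose $\mathcal X$ with special fiber $X$ and K-semistable generic fiber. After a finite base change, Theorem 2.1 gives a family $\mathcal Z$ over $\mathcal O$ with the same generic fiber and with K-polystable special fiber $Z$. From now on, $v=\operatorname{ord}_Z$. Note that $v(t)=1$.

If $v=\operatorname{ord}_X$, then $\mathcal X$ and $\mathcal Z$ are isomorphic in codimension one. They have the same anticanonical ring, so $X\simeq Z$ is K-polystable. Otherwise $v$ is exceptional over the smooth scheme $\mathcal X$, and $A>0$.

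The first lemma is the comparison of two fillings from [BX19]. We include the short argument.

**Lemma 6.1.** $A\le\iota S$.

*Proof.* Put $v'=\operatorname{ord}_X$ and $A'=A_{\mathcal Z}(v')-1$. For sufficiently divisible $m$, choose a basis $s_1,\dots,s_h$ of $R_{m\iota}=H^0(-mK_{\mathcal X})$ such that suitable multiples $s_i'=t^{-\nu_i}s_i$ form a basis of $H^0(-mK_{\mathcal Z})$. Comparing canonical divisors gives
$$\nu_i=v(s_i)-mA,\qquad v'(s'_i)=mA'-\nu_i.$$
Here $v'$ is computed by trivializing $-mK_{\mathcal Z}$. The divisor $D_m=\frac1{mh}\sum_i\{s_i'=0\}$ on $\mathcal Z$ therefore satisfies
$$v'(D_m)\ge A'+A-\iota S-o(1).$$

By Kawamata–Viehweg vanishing, the $s_i'$ restrict to a basis on $Z$. By inversion of adjunction, $(\mathcal Z,Z+\delta_m(Z)D_m)$ is lc. Since $Z$ is K-semistable, it follows that $v'(D_m)\le A'+o(1)$. ∎

The second lemma says that linear forms account for all but $2e$ of the numbers $a_l$.

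**Lemma 6.2.** *Assume $d\le n/2$. There is an integer $0\le m_0\le2e$ such that*
$$a_l\le\tau_{n+1+m_0-l}\qquad\text{for }m_0<l\le n.$$

*Proof.* Choose a coordinate $X_0$ with $v(X_0)=0$. Let $\mathcal L$ be the closure in $\mathcal Z$ of the divisor $\{X_0=0\}$ of the generic fiber. As $Z$ is irreducible and principal, $-K_{\mathcal Z}\sim\iota\mathcal L$. Along $Z_{\rm reg}$ the divisor $\mathcal L$ is Cartier, and we call its restriction $L$.

Choose a basis $s_1,\dots,s_N$ of $R_1$ and integers $b_1\ge\dots\ge b_N\ge0$ such that the $\sigma_p=t^{-b_p}s_p/X_0$ form a basis of $H^0(\mathcal Z,\mathcal L)$. Their restrictions $\bar\sigma_p$ span an $N$-dimensional space $W\subset H^0(Z_{\rm reg},L)$, which contains the rational function $1$. Let $\rho$ be the generic rank of the differentials $d\bar\sigma_p$, and set $m_0=N-1-\rho$.

Filter $W\otimes\mathcal O$ by the kernels of the jet maps of $L$. The $k$-th graded piece is a subsheaf of $\operatorname{Sym}^k\Omega\otimes L$. Its rank $\rho_k$ satisfies $\rho_0=1$, $\rho_1=\rho$ and $\sum\rho_k=N$.

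Normalize degrees so that $\deg L=1$. Symmetric powers preserve semistability in characteristic zero. By Theorem 2.2, the sheaf $\operatorname{Sym}^k\Omega\otimes L$ is therefore semistable of slope $1-k\iota/n$. Since $W\otimes\mathcal O$ has degree zero,
$$0\le\sum_k\rho_k\Big(1-\frac{k\iota}n\Big)\le N-\frac\iota n(N-1+m_0).$$
Thus $m_0\le1+N(e-1)/\iota$. As $N=\iota+d\le2\iota$, we get $m_0\le2e$.

The lattice $\Lambda^*$ is generated by the $d\sigma_p$ and $n-\rho$ further elements, while $\Lambda_0^*$ is generated by the $t^{b_p}d\sigma_p$. So $t^{b_p}(\Lambda^*/\Lambda_0^*)$ is generated by $n-\rho+p-1$ elements. This means that $a_{p+n-\rho}\le b_p$ for $p\le\rho$.

For $\theta<b_p$, the set $B_\theta$ lies in $\{s_1=\dots=s_p=0\}$. Hence $b_p\le\tau_{N-p}$ for $p>c$. Taking $l=p+n-\rho$ proves the lemma. ∎

## 7. Proofs of the main results

*Proof of Theorem 1.2.* Take $\mathcal X$, $\mathcal Z$ and $v$ as in §6. The automorphism group of $X$ is finite [Ben13], so it suffices to show that $X$ is K-polystable. Suppose it is not. Then $0<A\le\iota S$.

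All our inequalities are homogeneous in $A$, $S$, $a_l$, $\tau_j$ and $\operatorname{ch}_k$. We divide these numbers by $S$, so that
$$S=1,\qquad \sum_la_l=A\le n+1-e.$$
Set
$$M=\sum_l(a_l-1)_+,\qquad\Delta=\sum_j(1-\tau_j)_+.$$
By Proposition 4.1(1),
$$\sum_j(\tau_j-1)_+\le\Delta.\tag{7.1}$$

Put $L=\log(n/c)$ and $\kappa=cL^2/e$. Since $d\ge2c$, the hypothesis (1.1) gives $L>1$, $\kappa\le2/C$ and $n\ge2C$. Below, implied constants depend only on $\varepsilon$, and $C$ is large in terms of $\varepsilon$.

By concavity of the logarithm,
$$\log\deg X\le cL\le\kappa e,\qquad\eta\le2cL\le e/2.\tag{7.2}$$
Moreover $u_k\le d\log k$ and $\bar r_k\le c\min(k,d/c)$, so
$$\sum_kp_ku_k(\bar r_k+1)=O(dcL^2)=O(\kappa e^2).\tag{7.3}$$

*Step 1. We show that $\Delta=O(\kappa(M+e))$.*

Let $I=\lfloor\varepsilon n/2\rfloor$. For $1\le i\le I$ and all $k$, we have $2\bar r_k+2i\le(1-\varepsilon)n$. Proposition 4.1(1) then gives $\tau_{2\bar r_k+2i}\le2/\varepsilon$. By Theorem 3.1, Proposition 5.1 and (2.4),
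$$e\le\sum_kp_k\operatorname{ch}_k\le\eta\Big(1+\frac Mi\Big)+\frac{2\eta e}{\varepsilon i}+\sum_kp_ku_k\,\tau_{2\bar r_k+2i}.$$
Since $e=\eta+\sum_kp_ku_k$, this reads
$$\sum_kp_ku_k(1-\tau_{2\bar r_k+2i})\le\frac{\eta(M+2e/\varepsilon)}i.$$
The left side is also at most $e$, and we use that bound for $i\le c$. Summing over $i$ gives
$$\sum_kp_ku_k\sum_{i=1}^I(1-\tau_{2\bar r_k+2i})\le ec+O(\eta L(M+e))=O(\kappa e(M+e)).\tag{7.4}$$

The function $G(J)=\sum_{j<J}(1-\tau_j)$ is concave on $\{0,\dots,n+1\}$. It is nonnegative at both ends, and its maximum is $\Delta$. For $J=2\bar r_k+2I+2$, both $J$ and $n+1-J$ are at least $\varepsilon n/2$. Hence $G(J)\ge\varepsilon\Delta/4$. As the $\tau_j$ increase,
$$2\sum_{i=1}^I(1-\tau_{2\bar r_k+2i})\ge G(J)-G(2\bar r_k+2)\ge\frac{\varepsilon\Delta}4-2(\bar r_k+1).$$
Substitute this in (7.4), and use (7.3) and $\sum_kp_ku_k\ge e/2$. We obtain
$$\Delta=O(\kappa(M+e)).\tag{7.5}$$

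*Step 2. We show that $M+e\le11\Delta+3\kappa e$.*

Let $m_0\le2e$ be as in Lemma 6.2, and put $M_0=\sum_{l\le\min(m_0,n)}(a_l-1)_+$. That lemma and (7.1) give
$$M\le M_0+\Delta.\tag{7.6}$$

Let $j_0$ be the number of indices with $\tau_j<\frac12$. Then $1\le j_0\le2\Delta$. Put $q=n+1-j_0$. Since $\log x\ge-2(1-x)_+$ for $x\ge\frac12$, Proposition 4.1(2) and (7.2) give
$$-2\Delta\le\sum_{j\ge j_0}\log\tau_j\le\kappa e+\sum_{l\le q}\log a_l.$$
Write $\psi(a)=a-1-\log a\ge0$. Using $\sum_la_l\le n+1-e$, we get
$$e+\sum_{l\le q}\psi(a_l)+\sum_{l>q}a_l\le j_0+2\Delta+\kappa e\le4\Delta+\kappa e.$$
Both $\psi(a)$ and $a$ are at least $\frac12(a-1)_+-\frac15$. Apply this to the terms with $l\le m_0$, of which there are at most $2e$, and discard the others. The result is
$$\frac{2e}5+\frac{M_0}2\le4\Delta+\kappa e.$$
Together with (7.6), this proves the claim.

Steps 1 and 2 give $M+e=O(\kappa(M+e))$. Since $M+e>0$ and $\kappa\le2/C$, this is impossible once $C$ is large enough in terms of $\varepsilon$. ∎

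*Proof of Corollary 1.3.* The stack of smooth complete intersections of the given multidegree is separated and Deligne–Mumford [Ben13]. It therefore has a separated coarse moduli space of finite type. By Theorem 1.2, this space maps to the projective K-moduli space [LXZ22].

Every isomorphism between such complete intersections is linear, by the Lefschetz theorem. So the map is injective on closed points. By Zariski's main theorem, the coarse moduli space is open in a scheme that is finite over the K-moduli space. Hence it is quasi-projective. ∎
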